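# The mean action spectrum is an interval

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every zero-flux area-preserving diffeomorphism of a compact surface with boundary, the closure of the set of mean actions of periodic orbits is an interval. This answers a question of Hutchings. If the surface has genus zero, or the map is isotopic to the identity, we identify the interval: provided there is a periodic point, the action of every invariant measure is a limit of mean actions of periodic orbits. On the disk we also prove that gaps in the action spectrum are no longer than the area, which is sharp.

## 1. Introduction

Let $\Sigma$ be a compact connected surface with nonempty boundary, and let $\omega=d\lambda$ be an area form of total area $1$. A $C^\infty$ diffeomorphism $f$ has *zero flux* if $f^*\lambda-\lambda=dg$ for some function $g$. On the disk and the annulus, this holds for every $\lambda$ whenever $f$ preserves $\omega$ and each boundary circle.

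Let $\mathcal M_f$ be the space of invariant probability measures. The *action* of $\mu$ is $\mathcal A(\mu)=\int g\,d\mu$. The action of the uniform measure on a periodic orbit is its *mean action*, and $\mathcal A(\omega)$ is the *Calabi invariant*. Put
$$\mathcal S(f)=\{\text{mean actions of periodic orbits}\}\ \subset\ \mathcal I(f)=\mathcal A(\mathcal M_f).$$
All periodic orbits are counted, contractible or not.

### Previous results

Deng and Xia [DX] showed that, on the disk and annulus, two measures with different actions force infinitely many periodic orbits. Whether periodic orbits take the intermediate actions was left open; see [Q, §5].

Hutchings [H1] proved $\inf\mathcal S(f)\le\mathcal A(\omega)$ on the disk under boundary hypotheses, which were removed in [Pi, BP]. There are versions for the annulus [W, Q], for generic Hamiltonian maps of any surface [PP], and for general surfaces under additional hypotheses [H2]. Actions of arbitrary invariant measures were computed for a class of pseudo-rotations in [BLP].

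Hutchings asked whether $\overline{\mathcal S(f)}$ is always an interval ([H2]; see [ACPS, Question 1.1]). This was known for autonomous disk maps [BLP] and monotone twist maps (see [ACPS]). The best general result is due to Alizadeh, Cristofaro-Gardiner, Pirnapasov and Shelukhin [ACPS]: on the disk, $\overline{\mathcal S(f)}$ *contains* a nontrivial interval unless $f$ is periodic or a pseudo-rotation.

### New results

**Theorem 1.** *Let $f$ have zero flux and at least one periodic point. Then $\overline{\mathcal S(f)}$ is a compact interval, possibly a point, and it contains the Calabi invariant.*

There is no assumption on the genus, the mapping class, nondegeneracy, or the behavior at the boundary.

**Theorem 2.** *Suppose in addition that $\Sigma$ has genus zero or that $f$ is isotopic to the identity. Then*
$$\overline{\mathcal S(f)}=\mathcal I(f).$$
*In these cases, the existence of a periodic point is automatic if $\mathcal I(f)$ is not a point.*

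**Theorem 3.** *For an area-preserving diffeomorphism of the closed disk of area $1$, the set of actions of fixed points has no gap of length greater than $1$. Hence, if $x,x'$ are fixed by $f^n$, every closed interval of length $1/n$ between their mean actions contains the mean action of a fixed point of $f^n$. The constant $1$ is optimal.*

We do not prove Theorem 2 for arbitrary mapping classes in positive genus.

### Method

For Theorem 1, we show that the homology classes of periodic orbits, in the complement of finitely many periodic orbits, form a set with connected closure. We then show that these classes control the action. This step, and Theorem 2, use the Weyl law for periodic Floer homology (PFH).

Differentiating a Weyl law is an idea from the equidistribution theorems of Irie [I] and Prasad [Pr]. A related deformation argument appears in [H2]. The relation between action and linking comes from [GG, BHS].

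## 2. Notation

Throughout, $\vartheta\in\mathbb R/\mathbb Z$ is the angle in the plane. We fix a smooth nondecreasing function $\chi$ equal to $0$ on $(-\infty,1/3]$ and $1$ on $[2/3,\infty)$.

Replacing $f$ by $f^m$ multiplies $\mathcal S$ and $\mathcal I$ by $m$. We therefore assume that $f$ preserves each boundary circle.

The mapping torus $M=\Sigma\times[0,1]/(z,1)\sim(fz,0)$ carries the coordinate $s$, the vector field $X=\partial_s$, and the closed form $\omega_f$ induced by $\omega$. For a 1-form $\beta$, its *average* over $\mu$ is
$$\langle\beta,\mu\rangle=\int_\Sigma\int_0^1\beta(X)\,ds\,d\mu .$$
The form $\Lambda=\lambda+d(\chi(s)g)$ is a primitive of $\omega_f$, and $\langle\Lambda,\mu\rangle=\mathcal A(\mu)$.

For a finite invariant set $P\subset\operatorname{int}\Sigma$, let $\Sigma_P$ be obtained by replacing each point of $P$ by its circle of directions. The map $f$ lifts smoothly to $\Sigma_P$, with mapping torus $M_P$.

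Every $\mu\in\mathcal M_f$ has an invariant lift to $\Sigma_P$. Averaging closed forms gives a class $[\mu]_P\in H_1(M_P;\mathbb R)$. It is independent of the lift, because a circle homeomorphism has a unique rotation number. For $y\in H^1(M_P;\mathbb R)$, write $y(\mu)=y([\mu]_P)$. We extend these notations linearly to signed measures.

Let $\mathcal E\subset\mathcal M_f$ consist of the measures of interior periodic orbits, together with one chosen invariant measure on each boundary circle. All invariant probability measures on one boundary circle have the same classes. They also have the same action, since $\Lambda$ restricts to a closed form on $\partial M$. Thus
$$\mathcal S(f)\subset\mathcal A(\mathcal E),\qquad \mathcal A(\mathcal E)\setminus\mathcal S(f)\text{ is finite}.\tag{1}$$

**Iteration principle.** Pulling a form back to the mapping torus of $f^m$ multiplies averages by $m$ and preserves periods on the boundary circles of the fiber. So an inequality between averages, proved for all maps with an additive error depending only on these periods, holds with no error.

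## 3. A mean value inequality from PFH

Let $s:N\to\mathbb R/\mathbb Z$ be a fibration with closed connected oriented surface fibers. Let $\Omega$ be a closed 2-form that is positive on fibers, has fiber area $A$, and has rational cohomology class. Thus $(N,\Omega)$ is the mapping torus of a rational area-preserving map.

Let $\mathcal B$ be the convex set of 1-forms $\beta$ for which $\Omega+d\beta$ is positive on fibers. The *characteristic field* of $\Omega+d\beta$ is the vector field in its kernel on which $ds=1$. A closed orbit $\gamma$ has degree $\int_\gamma ds$. The *average* of a 1-form over $\gamma$ is its integral divided by the degree.

Given an integral 1-cycle $\Theta_d$ of degree $d$, define
$$\operatorname{Spec}_d(\beta)=\Big\{\int_Z\Omega+\int_\alpha\beta\Big\}.$$
Here $\alpha$ ranges over positive integer combinations of closed orbits of $\Omega+d\beta$, and $Z$ over integral chains with $\partial Z=\alpha-\Theta_d$.

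**PFH spectral invariants** ([CPZ, Theorems 1.4, 1.5 and §5.1]; see also [EH] and [Pr, §2]). *For an unbounded set of degrees $d$, there are cycles $\Theta_d$ and functions $c_d:C^\infty(N)\to\mathbb R$ such that:*

- **(P1)** $c_d(H)-c_d(K)\le\max(H-K)$.
- **(P2)** $d\cdot c_d(H)\in\operatorname{Spec}_d(H\,ds)$, *and this set has measure zero.*
- **(P3)** $c_d(H)-c_d(0)\to A^{-1}\int_NH\,ds\wedge\Omega$ *as $d\to\infty$.*

Our $c_d(H)$ is obtained from the usual invariant by adding $\int_{\Theta_d}H\,ds$ and dividing by $d$.

**Proposition 4.** *The $c_d$ extend to $\mathcal B$ with the following properties. For $\beta_0,\beta_1\in\mathcal B$, put $\beta=\beta_1-\beta_0$ and $\Omega_t=\Omega+d(\beta_0+t\beta)$. Then*
$$\lim_{d\to\infty}\big(c_d(\beta_1)-c_d(\beta_0)\big)=\frac1A\int_N\beta\wedge\big(\Omega_0+\tfrac12d\beta\big),\tag{W}$$
$$c_d(\beta_1)-c_d(\beta_0)\le\sup_\gamma\frac1{\deg\gamma}\int_\gamma\beta .\tag{M}$$
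*The supremum is over closed orbits of degree at most $d$ of the forms $\Omega_t$, $0\le t\le1$.*

*Proof.* Take any smooth path $\beta_t$ in $\mathcal B$ starting at $0$. Write $\Omega_t=\Omega+d\beta_t$, with characteristic field $X_t$, and put $K_t=\dot\beta_t(X_t)$. There is a unique field $V_t$ tangent to the fibers with
$$\iota_{V_t}\Omega_t+\dot\beta_t=K_t\,ds .$$
Its flow $\psi_t$ satisfies $\psi_t^*\Omega_t=\Omega+d(H^tds)$, where $H^t=\int_0^tK_r\circ\psi_r\,dr$.

Move a cycle $\alpha$ by $\psi_t$, and add the swept chain to $Z$. Its $\beta_t$-action then has derivative
$$\int_{\psi_t\alpha}(\iota_{V_t}\Omega_t+\dot\beta_t)=\int_\alpha\dot H^t\,ds .$$
Hence $\operatorname{Spec}_d(\beta_t)=\operatorname{Spec}_d(H^tds)$.

Define $c_d(\beta_t)=c_d(H^t)$. This is independent of the path: along a linear homotopy of paths with fixed ends, it varies continuously in a set of measure zero.

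Since $\int\dot H^tds\wedge\Omega=\int\dot\beta_t\wedge\Omega_t$, property (P3) gives (W). Property (P1) gives, along any path in $\mathcal B$,
$$c_d(\beta_1)-c_d(\beta_0)\le\int_0^1\max_N\dot\beta_t(X_t)\,dt.\tag{2}$$

To prove (M), call its right side $B$, and fix $\beta_t=\beta_0+t\beta$ and $\varepsilon>0$. Let $\Gamma$ be the compact union of the closed orbits of $X_t$ of degree at most $d$. Averaging $\beta(X_t)$ along the flow for time $d!$ gives smooth functions $K,u$ with
$$\beta(X_t)=K+du(X_t),\qquad K\le B\text{ on }\Gamma.$$
Write $K=K_1+K_2$, with $K_1\le B+\varepsilon$ everywhere and $K_2=0$ near $\Gamma$. Put $\beta'=du+K_2\,ds$.

For small $h$, all closed orbits of degree at most $d$ for $\beta_t+h\beta'$ lie near $\Gamma$, where $\beta'=du$. So the spectrum is independent of small $h$, and $c_d(\beta_t+h\beta')=c_d(\beta_t)$. Since $(\beta-\beta')(X_t)=K_1$, inequality (2) gives
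$$c_d(\beta_t+h\beta)-c_d(\beta_t)\le h(B+\varepsilon)+O(h^2)\qquad(h>0).$$
The continuous function $t\mapsto c_d(\beta_t)$ therefore has upper right derivative at most $B$. ∎

## 4. Bounding averages by periodic orbits

### 4.1. Two elementary facts

**(E1)** Suppose that $\rho_i\ge0$ and $ds(X_i)=1$. If a sum or integral of the forms $\rho_i\,\iota_{X_i}\mathrm{vol}$ is positive on fibers, its characteristic field is pointwise a convex combination of the $X_i$.

**(E2)** Suppose that a planar path consists of $k$ pieces, each contained in a line. If $u$ vanishes near $0$ and $|u|\le1$, then
$$\Big|\int u(|z|)\,d\vartheta\Big|\le k/2 .$$
Indeed, on a line the integral depends only on the endpoints, and a line subtends at most half a turn.

Put $b_\delta=\chi(|z|/\delta)\,d\vartheta$. The form $db_\delta$ is nonnegative, has mass $1$, and is supported in the disk of radius $\delta$.

A *shear* is an orientation-preserving diffeomorphism that moves points only horizontally, or only vertically. Linear interpolation joins it to the identity through shears. A map $\mathrm{id}+(h_1,h_2)$ that is $C^1$-close to the identity is a product of two shears, the first being $\mathrm{id}+(0,h_2)$.

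### 4.2. Capping the boundary

Attach to each boundary circle a disk $D_i$ of area $a_i\le1$, with polar coordinates in which $\omega=da\wedge d\vartheta$. Call the resulting closed surface $\hat\Sigma$.

Consider the germ of $f$ along a boundary circle. Conjugate it by dilations of the coordinate $a-a_i$. This deforms it, without changing its boundary values, to the cotangent lift of its boundary map. That lift is deformed to the identity by lifting a linear isotopy of the circle which moves points by less than one turn.

So the germ is the time-one map of a Hamiltonian $H_s$ that vanishes on the boundary and satisfies $\int_0^1\max_{\partial D_i}|\partial_aH_s|\,ds\le1$. Extend $H$ smoothly into $D_i$, and cut it off in a collar of small width $r$, using a cutoff of slope at most $2/r$. We obtain an area-preserving extension $F$ of $f$ that is the identity near the centers. On each cap,
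$$|H|\le1,\qquad\int_0^1\max|\partial_aH_s|\,ds\le4 .$$
Let $N$ be the mapping torus of $F$. Over a cap it is $D_i\times\mathbb R/\mathbb Z$, with $\omega_F=d(a\,d\vartheta+H\,ds)$.

Let $\beta$ be either a closed form on $M_P$ or the form $\Lambda$. Put $e=0$ in the first case and $e=1$ in the second. After adding an exact form, $\beta$ extends to the caps minus their centers as
$$(ea+\kappa_i)\,d\vartheta+(eH+l_i)\,ds,\tag{3}$$
where $ea_i+\kappa_i$ is its period on $\partial D_i$.

The average of (3) over any invariant probability measure in the closed cap differs from $l_i$ by at most a constant depending only on that period. In particular:

**(C)** *Every such average is within $C$ of the average over the boundary circle, where $C$ depends only on the period on that circle.*

This remains true if the $d\vartheta$ term is multiplied by a cutoff function of $a$ that vanishes near $0$ and equals $1$ on the support of $H$ and near $\partial D_i$.

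Taking $\beta=\Lambda$ shows that $[\omega_F]$ is Poincaré dual to the combination of the center orbits with coefficients $-\kappa_i$. We always choose the $a_i$ so that these coefficients are rational. Then §3 applies, and the $a_i$ can be arbitrarily small.

### 4.3. The homology class of the area

**Proposition 5.** *For every $P$ and every $y\in H^1(M_P;\mathbb R)$,*
$$y(\omega)\le\sup_{\nu\in\mathcal E}y(\nu).$$

*Proof.* Scale $y$ so that its periods on the boundary circles of $\Sigma_P$ have absolute value at most $1$. By the iteration principle, we may assume that $P$ consists of fixed points, and we may allow a universal additive error.

Cap off, add the centers to $P$, and extend $y$ by (3). Let $B$ be the supremum of $y$ over the periodic orbits of $F$. Let $\hat\omega$ be normalized area on $\hat\Sigma$. By (C), and because the caps can be arbitrarily small, it suffices to prove
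$$y(\hat\omega)\le B+15.\tag{4}$$

The germ of $F$ at $p\in P$ is a product of six shears fixing $p$: four linear ones for its derivative, and two for the remainder. So a tube about the orbit of $p$ has coordinates $(z,s)$ in which $X=\partial_s+Z_s$ and $Z_s(0)=0$. On each of six time intervals, $Z_s$ is everywhere horizontal or everywhere vertical.

Represent $y$ by a closed form $\eta$ equal to $y_p\,d\vartheta+l_p\,ds$ in these tubes, where $|y_p|\le1$. Replacing $d\vartheta$ by $b_\delta$ gives a smooth form $\eta_\delta$ on $N$. For small $0<\delta<\delta_0$ and rational $\varepsilon>0$, put
$$\Omega=\omega_F+\varepsilon\sum_pdb_{\delta_0},\qquad\zeta=\sum_p(b_\delta-b_{\delta_0}),$$
with one summand in each tube. The class $[\Omega]$ is rational. Apply (M) to the three segments
$$0\ \longrightarrow\ \varepsilon\zeta\ \longrightarrow\ \varepsilon\zeta+\varepsilon\eta_\delta\ \longrightarrow\ \varepsilon\eta_{\delta_0}.$$

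Every 2-form along this path is $\omega_F$ plus nonnegative multiples of $db_\delta$ and $db_{\delta_0}$ in the tubes. By (E1), its characteristic field there is $\partial_s+\rho Z_s$, with $0<\rho\le1$.

A trajectory meeting a $\delta_0$-tube during $0\le s\le1$ stays in the coordinate tube throughout that interval. Its projection to the $z$-plane has six straight pieces. By (E2), the first and third segments contribute at most $3\varepsilon$ and $6\varepsilon$.

On the second segment, fix $d$ and let $\delta\to0$. The characteristic fields converge uniformly to $X$. Hence closed orbits of degree at most $d$ subconverge to closed orbits of $X$.

- If the limit is not an orbit in $P$, the averages of $\eta_\delta$ converge to a number at most $B$.
- If the limit is the orbit of $p\in P$, the averages are within $3$ of $l_p$. So is the value of $y$ on that orbit, by (E2) for the linearized flow.

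Therefore, for every $d$,
$$c_d(\varepsilon\eta_{\delta_0})-c_d(0)\le\varepsilon(B+15).$$
Apply (W), divide by $\varepsilon$, and let $\varepsilon\to0$. This gives $\langle\eta_{\delta_0},\hat\omega\rangle\le B+15$. The functions $\eta_{\delta_0}(X)$ are uniformly bounded, so letting $\delta_0\to0$ proves (4). ∎

### 4.4. The action of a measure

**Proposition 6.** *The inequalities*
$$\inf\mathcal A(\mathcal E)\le\mathcal A(\mu)\le\sup\mathcal A(\mathcal E)$$
*hold for $\mu=\omega$. They hold for every $\mu\in\mathcal M_f$ if $\Sigma$ has genus zero or $f$ is isotopic to the identity.*

*Proof.* Extend $\Lambda$ to a smooth form $\beta$ on $N$, using (3) and the cutoff described after (C). Then $d\beta$ is a function multiple of $\omega_F$.

Let $B$ be the supremum of the averages of $\beta$ over periodic orbits of $F$. By (C) and the iteration principle, it suffices to prove $\langle\beta,\mu\rangle\le B$. For the area, we prove this for $\hat\omega$ and then shrink the caps. The lower bounds follow by using $-\beta$.

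For small $h$, the forms $\omega_F+t\,d\beta$, $0\le t\le h$, all have characteristic field $X$. Applying (M) and (W), dividing by $h$, and letting $h\to0$ gives $\langle\beta,\hat\omega\rangle\le B$.

Now assume one of the two extra hypotheses. By ergodic decomposition, we may take $\mu$ ergodic. If it has an atom, it is periodic. So assume that it has no atoms.

**Step 1: rational approximation.** We claim that the classes of $\mathcal M_f$ span a rational subspace of $H_1(N;\mathbb R)$. In genus zero this is clear, since $H_1(N;\mathbb R)=\mathbb R$.

In positive genus, we use the following theorem of [GLP]. Let a homeomorphism of a closed surface of genus at least two be isotopic to the identity, and preserve a fully supported probability measure with zero rotation vector. Then the rotation vector of every ergodic measure is a limit of rotation vectors of periodic orbits.

To apply it, close $\Sigma$ with a one-holed torus on one boundary circle and disks on the others. Extend an area-preserving isotopy from the identity to $f$ by cutting it off in outer collars. Its flux vanishes, so area has zero rotation vector. Orbits outside $\Sigma$ have zero rotation vector, as do the measures on $\partial\Sigma$. Hence the rotation vectors of $\mathcal M_f$ have a rational affine span, which proves the claim.

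Add to $\mu$ small positive multiples of finitely many measures whose classes span this subspace, and normalize. This gives $\mu_j\to\mu$ in $\mathcal M_f$, with rational classes and with largest atoms tending to zero.

**Step 2: coordinates.** The map $F$ is isotopic to the identity relative to a cap center $p_0$. Immerse $\hat\Sigma\setminus\{p_0\}$ in the plane. This defines horizontal and vertical directions, and differences $z-w$ of nearby points.

Cutting off the isotopy near $p_0$ gives $F=F_2F_1$. Here $F_1$ is given by an isotopy compactly supported in $\hat\Sigma\setminus\{p_0\}$, and $F_2$ by an isotopy supported near $p_0$. Subdivide the first isotopy to write $F_1$ as a product of shears.

We obtain an identification $N=\hat\Sigma\times\mathbb R/\mathbb Z$ with $X=\partial_s+Z_s$. On each of $k$ time intervals, $Z_s$ is parallel to one fixed axis near all trajectories $w(s)$ of points $w\in\Sigma$. We take the isotopy to be stationary near $s=0,1$.

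**Step 3: smoothing the measure.** Let $e_w(z,s)=z-w(s)$, defined near the trajectory of $w$. For small $0<\delta<\delta_0$, put
$$\sigma_\delta=\int e_w^*\,db_\delta\;d\mu_j(w),\qquad\zeta=\int e_w^*(b_\delta-b_{\delta_0})\,d\mu_j(w).$$
Invariance of $\mu_j$ makes these smooth forms on $N$. The form $\sigma_\delta$ is closed and nonnegative on fibers, and $d\zeta=\sigma_\delta-\sigma_{\delta_0}$.

For every 1-form $\eta$, we have $\int_N\eta\wedge\sigma_\delta\to\langle\eta,\mu_j\rangle$ as $\delta\to0$. In particular, $[\sigma_\delta]$ is dual to the class of $\mu_j$, and is rational.

Fix a rational $\varepsilon>0$. Choose $h>0$ such that $\varepsilon\omega_F+t\,d\beta$ is positive on fibers for $0\le t\le h$. With $\Omega=\sigma_{\delta_0}+\varepsilon\omega_F$, apply (M) to
$$0\ \longrightarrow\ \zeta\ \longrightarrow\ \zeta+h\beta\ \longrightarrow\ h\beta .$$

The form $e_w^*db_\delta$ annihilates $\partial_s+w'(s)$. By (E1), every characteristic field along the path is therefore within $O(\delta_0)$ of $X$. Near the trajectories $w(s)$, its fiber component remains parallel to the axis of the current time interval.

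Let $\gamma(s)$, $0\le s\le1$, be a trajectory of such a field. If it comes within $\delta_0$ of $w(s)$, Gronwall's inequality keeps it within $C_1\delta_0$ for the whole interval. The difference $\gamma(s)-w(s)$ then has $k$ straight pieces. By (E2),
$$\Big|\int_\gamma\zeta\Big|\le\frac k2\,m_j(\delta_0),$$
where $m_j(\delta_0)$ is the supremum of the $\mu_j$-masses of balls of radius $C_1\delta_0$. This bound is independent of $\delta$. The first and third segments thus contribute at most $k\,m_j(\delta_0)$ in total.

On the second segment, the fields are within $O(\delta)$ of $X$. For fixed $d$, their closed orbits of degree at most $d$ subconverge in $C^1$ to closed orbits of $X$. Letting $\delta\to0$, and then using (W), gives
$$\frac hA\int_N\beta\wedge\big(\sigma_{\delta_0}+\varepsilon\omega_F+\tfrac h2d\beta\big)\le k\,m_j(\delta_0)+hB,$$
where $A=1+\varepsilon\operatorname{Area}(\hat\Sigma)$.

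As $\delta_0\to0$, the number $m_j(\delta_0)$ tends to the largest atom of $\mu_j$. Next let $j\to\infty$. Finally divide by $h$ and let $h\to0$, then $\varepsilon\to0$. We obtain $\langle\beta,\mu\rangle\le B$. ∎

## 5. Connectedness in homology

**Proposition 7.** *For every $P$, the closure $R_P$ of $\{[\nu]_P:\nu\in\mathcal E\}$ is connected.*

*Proof.* It suffices to join any two of these classes by a connected subset of $R_P$. We may enlarge $P$ and pass to iterates, since the resulting sets map continuously into $R_P$. So it suffices to join the classes carried by the boundary circles of $\Sigma_P$.

We use Kerékjártó's form of the Poincaré–Birkhoff theorem [Gu]. If a lift of a homeomorphism of a closed annulus moves the two boundary lines in opposite directions, then either the lift has a fixed point, or, in a finite cover of the annulus, some essential simple closed curve is disjoint from its image.

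The second alternative is impossible when the interior of the annulus covers $\operatorname{int}\Sigma_P$ and the map lifts an iterate of $f$. Indeed, the curve can be taken smooth and interior. By zero flux and Stokes' theorem, the region between the curve and its image would have zero area.

Thus, in such an annulus, every rational number strictly between the boundary rotation numbers is realized by an interior periodic orbit. This settles the case where $\Sigma_P$ is an annulus. The disk case is trivial.

Otherwise, apply the Nielsen–Thurston classification [FLP]. After iteration, $f$ is isotopic relative to $\partial\Sigma_P$ to a map $\varphi$ preserving each member of a decomposition into:

- annuli, namely neighborhoods of the reducing curves and collars of the boundary;
- pieces of negative Euler characteristic, on which $\varphi$ is the identity or is pseudo-Anosov with all boundary prongs fixed.

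Identify the two mapping tori using the isotopy. Associate to each piece the convex set of classes of its $\varphi$-invariant probability measures. Associate to each annulus the segment joining the classes of its two boundary circles.

The union of these finitely many compact convex sets is connected and contains all the boundary classes. Unless it is a point, it is the union of those members that are not points. It remains to show that these members lie in $R_P$. An identity piece gives a point.

*Pseudo-Anosov pieces.* After collapsing its boundary circles, such a piece is a factor of a mixing subshift of finite type [FLP]. Hence measures on regular periodic orbits are dense among its invariant measures [Si].

The class of a measure depends continuously on its image in the collapsed piece. Indeed, a limit of invariant lifts is an invariant lift, and all invariant lifts have the same class. So the classes of regular interior periodic orbits are dense in the associated convex set.

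A regular interior fixed point of $\varphi^n$ in a pseudo-Anosov piece forms an essential Nielsen class [JG]. Thus $f^n$ has a fixed point whose closed orbit is freely homotopic to it. The convex set therefore lies in $R_P$.

*Annuli* (compare [L]). Give $\Sigma_P$ a hyperbolic metric with geodesic boundary, and compactify its universal cover to a closed disk. Let $T$ be the deck transformation of the core $c$ of the annulus. Remove the two ends of its axis and divide by $T$. The result is a closed annulus whose interior covers $\operatorname{int}\Sigma_P$.

Corresponding lifts of $f$ and $\varphi$ commuting with $T$ extend to the boundary and agree there. Their boundary translation numbers equal the translation numbers $\rho_-,\rho_+$ of the lift of $\varphi$ on the two sides of the original annulus.

This is immediate for a side in $\partial\Sigma_P$. For a side adjoining a piece, compose the lift with a power of $T$ so that it has a fixed point on that side. It then fixes an ideal point on that side other than the ends of the axis: a limit point of the lifted identity piece, or the end of a boundary separatrix of the pseudo-Anosov piece. Both translation numbers are then zero.

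The associated segment has endpoints $v+\rho_\pm[c]$, where $v$ is the class determined by the chosen lift. For every rational $\rho$ strictly between $\rho_-$ and $\rho_+$, Poincaré–Birkhoff gives a periodic orbit of $f$ with class $v+\rho[c]$. Hence the segment lies in $R_P$ if it is not a point. ∎

## 6. Linking, and the proofs of Theorems 1 and 2

### 6.1. Reciprocity

Each boundary torus $T$ of $M_P$ corresponds to a measure $\nu_T\in\mathcal E$. Let $T_0=T\cap\{s=0\}$, oriented as part of $\partial\Sigma_P$. For $y\in H^1(M_P;\mathbb R)$, define the signed measure
$$\partial y=\sum_Ty(T_0)\,\nu_T.$$
It is unchanged when $P$ is enlarged. Define $\partial\Lambda$ by the same formula, using the periods of $\Lambda$. It is a fixed combination of the measures on $\partial\Sigma$.

For closed forms $\eta,\eta'$ on $T$, we have
$$\int_T\eta\wedge\eta'=\pm\big(\eta(T_0)\,\eta'(\nu_T)-\eta'(T_0)\,\eta(\nu_T)\big),$$
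with a sign independent of $T$. Stokes' theorem on $M_P$, applied to $\eta\wedge\eta'$ and to $\eta\wedge\Lambda$, therefore gives
$$y(\partial y')=y'(\partial y),\tag{5}$$
$$\mathcal A(\partial y)=y(\partial\Lambda)-y(\omega).\tag{6}$$

Let $\bar H$ be the quotient of $H_1(M;\mathbb R)$ by the classes of the boundary circles of $\Sigma$. It is also the quotient of $H_1(M_P;\mathbb R)$ by the classes of the boundary circles of $\Sigma_P$.

By Poincaré–Lefschetz duality, a class on $\partial M_P$ extends over $M_P$ exactly when its dual cycle bounds in $M_P$. Consequently, *a combination of the $\nu_T$ is of the form $\partial y$ if and only if its class in $\bar H$ vanishes.*

### 6.2. Compactness

Regard cohomology classes as functions on $\mathcal M_f$, which has the weak topology.

**Lemma 8.** *There is a compact set $\mathcal K\subset C(\mathcal M_f)$ with the following property. For every $P$, every $y\in H^1(M_P;\mathbb R)$ for which $\partial y$ has total variation at most $3$ belongs to $\mathcal K+H^1(M;\mathbb R)$.*

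*Proof.* Enlarge $\Sigma$ to $\Sigma'$ by attaching collars, extend $f$ smoothly, and immerse $\Sigma'$ in the plane. Fix $z_0\in\Sigma'\setminus\Sigma$. Fix a linear space $\mathcal H$ of closed forms mapping isomorphically onto $H^1(\Sigma';\mathbb R)$.

For $w\in\Sigma$, choose a closed form on $\Sigma'\setminus\{w\}$ of the shape
$$\lambda_w=\big(1-\chi(|z-w|/r)\big)\,d\vartheta(z-w)+\lambda'_w.$$
Here $r$ is small and fixed, and $\lambda'_w$ is smooth in both variables. This is possible because $H^2(\Sigma';\mathbb R)=0$.

The form $f^*\lambda_{f(w)}-\lambda_w$ has no residue at $w$. Thus
$$f^*\lambda_{f(w)}-\lambda_w=\kappa_w+d_zG(z,w),\qquad\kappa_w\in\mathcal H,\quad G(z_0,w)=0.$$
Locally near the diagonal, $G$ is a smooth function plus a branch of
$$\vartheta(fz-fw)-\vartheta(z-w).$$
So $G$ extends continuously to the compact space obtained from $\Sigma\times\Sigma$ by replacing the diagonal with the bundle of tangent directions. The map $f\times f$ extends to this space as well.

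For $\mu,\mu'\in\mathcal M_f$, let $L(\mu,\mu')$ be the integral of $G$ against an invariant lift of $\mu\times\mu'$. This is independent of the lift. Indeed, $\mu\times\mu'$ charges the diagonal only at countably many periodic points. Over each such orbit, the integral is determined by the translation number of the derivative acting on directions.

A weak limit of invariant lifts is an invariant lift. Hence **$L$ is jointly continuous on $\mathcal M_f\times\mathcal M_f$.**

Given $y$, put $\xi=-(\partial y)|_P$. The restriction of $y$ to the fiber is represented by $\int\lambda_w\,d\xi(w)+e$, for some $e\in\mathcal H$. Its class is $f$-invariant, so
$$(1-f^*)[e]=\int[\kappa_w]\,d\xi(w).$$
The right side is uniformly bounded. Thus this equation also has a solution $e'$ in a fixed bounded subset of $\mathcal H$.

The form $\eta'=\int\lambda_w\,d\xi(w)+e'$ satisfies $f^*\eta'-\eta'=dU$, with
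$$U=\int G(\cdot,w)\,d\xi(w)+u .$$
Here $u$ lies in a fixed bounded subset of a finite-dimensional space of smooth functions. The closed form $\eta'+d(\chi(s)U)$ on $M_P$ defines a class $y'$ with
$$y'(\mu)=L(\mu,\xi)+\int u\,d\mu .$$
These functions are uniformly bounded and equicontinuous. Finally, $y-y'$ vanishes on the circles over $P$, so it comes from $H^1(M;\mathbb R)$. ∎

### 6.3. There is no gap

**Proposition 9.** *The closure of $\mathcal A(\mathcal E)$ is an interval.*

*Proof.* Suppose that a gap of length $\ell>0$ splits $\mathcal E$ into nonempty sets $\mathcal E_-$ and $\mathcal E_+$, lying below and above the gap.

Choose a countable dense set $\mathcal D\subset\mathcal E$. Choose $\nu_1,\dots,\nu_r\in\mathcal E$ whose classes form a basis of the span of $\mathcal E$ in $\bar H$. For $\xi\in\operatorname{span}\mathcal E$, let $\pi\xi$ be the combination of the $\nu_i$ with the same class in $\bar H$.

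Let $P_1\subset P_2\subset\cdots$ be finite invariant sets exhausting the interior orbits that occur in $\mathcal D\cup\{\nu_1,\dots,\nu_r\}$. By Proposition 7, the closures of the classes of $\mathcal E_-$ and $\mathcal E_+$ meet in every $H_1(M_{P_j};\mathbb R)$. We can therefore choose $\mu_j^\pm\in\mathcal E_\pm$ such that
$$[\mu_j^+-\mu_j^-]_{P_i}\to0\quad\text{as }j\to\infty,\text{ for each fixed }i .$$

Put $\xi_j=(1-\pi)(\mu_j^+-\mu_j^-)$. The coefficients of the correction term tend to zero. Hence $\xi_j$ has total variation at most $3$ for large $j$, and
$$[\xi_j]_{P_i}\to0\text{ for each }i,\qquad\liminf_j\mathcal A(\xi_j)\ge\ell.\tag{7}$$

The class of $\xi_j$ in $\bar H$ is zero. So $\xi_j=\partial y_j$ for a class $y_j$ on a sufficiently large blow-up. By adding an element of $\bar H^*\subset H^1(M;\mathbb R)$, we arrange that $y_j(\nu_i)=0$ for all $i$. This does not change $\partial y_j$.

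Fix $\nu\in\mathcal D$. For some $i$, there is $y^\nu\in H^1(M_{P_i};\mathbb R)$ with $\partial y^\nu=\nu-\pi\nu$. By (5) and (7),
$$y_j(\nu)=y_j(\partial y^\nu)=y^\nu(\xi_j)\to0 .$$

By Lemma 8, write $y_j=y_j'+y_j''$, with $y_j'\in\mathcal K$ and $y_j''\in H^1(M;\mathbb R)$. The functions $y_j''|_{\overline{\mathcal E}}$ lie in a finite-dimensional space and are bounded at each point of the dense set $\mathcal D$. They are therefore uniformly bounded.

Thus the functions $y_j|_{\overline{\mathcal E}}$ form a precompact family. Since they tend to zero on $\mathcal D$,
$$\sup_{\nu\in\mathcal E}|y_j(\nu)|\to0 .$$
In particular, $y_j(\partial\Lambda)\to0$. Proposition 5, applied to $\pm y_j$, gives $y_j(\omega)\to0$. Now (6) gives $\mathcal A(\xi_j)\to0$, contradicting (7). ∎

**Proof of Theorems 1 and 2.** By Proposition 9, $J=\overline{\mathcal A(\mathcal E)}$ is a compact interval contained in $\mathcal I(f)$.

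If $J$ has positive length, (1) shows that $\mathcal S(f)$ is dense in $J$. If $J$ is a point and $f$ has a periodic point, then $\mathcal S(f)=J$.

By Proposition 6, $J$ contains $\mathcal A(\omega)$. Under either hypothesis of Theorem 2, the same proposition gives $J=\mathcal I(f)$. ∎

## 7. The sharp bound on the disk

This section is independent of PFH. We use the spectral invariant $c$ of the point class on a symplectic two-torus [Sc], with the convention $\iota_{X_K}\omega=dK$. It has these properties:

- $c(K)$ is the action $\int_0^1K_t(\gamma(t))\,dt+\int_{\text{capping}}\omega$ of a contractible one-periodic orbit $\gamma$.
- $\int_0^1\min(K_t-K'_t)\,dt\le c(K)-c(K')\le\int_0^1\max(K_t-K'_t)\,dt$.
- $c(U)=\min U$ for $C^2$-small autonomous $U$.

If $U$ depends on only one torus coordinate, then $c(U)=\min U$ without smallness. Indeed, the contractible orbits of $tU$ are constant. So $c(tU)/t$ varies continuously among the critical values of $U$, and is therefore constant.

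**Proof of Theorem 3.** Use coordinates $(a,\vartheta)$ on the disk, with $0\le a\le1$ and $\lambda=a\,d\vartheta$. Let $\tilde f$ lift the boundary map, and let $\theta$ be its translation number. Normalize $g=\tilde f-\mathrm{id}$ on the boundary. Boundary fixed points then have action $\theta$.

Suppose that $(u,v)$ is a gap with $v-u>1$. Put $k=\lfloor\theta\rfloor+1$. We claim that $v\le k$.

Assume that $v>k$. Choose a closed interval $J\subset(u,v)$ with $\max J>k$ and length greater than $1+\varepsilon$, for some $\varepsilon>0$.

The value $v$ is the action of an interior fixed point. After conjugating by a compactly supported area-preserving map, we may take this point to be the center.

By the theorems of Smale and Moser, there is an area-preserving isotopy from the identity to $f$ that fixes the center and restricts on the boundary to
$$\vartheta\mapsto\vartheta+t\big(\tilde f(\vartheta)-\vartheta-k\big).$$
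This moves all boundary points strictly backward. Its Hamiltonian $K_t$ therefore has $\partial_aK_t>0$ on the boundary. We normalize it so that $K_t=v$ at the center. Then $g=\int_0^1(K_t+\lambda(X_K))\,dt$ along trajectories, and the boundary value $k_t$ of $K_t$ has mean $k$.

Since $K_t-v$ vanishes to second order at the center, a $C^1$-small cutoff makes $K_t=v$ on $\{a\le\delta\}$. This changes the time-one map and its action function by a uniformly small amount. So there is still no fixed point with action in $J$.

Regard $\{0<a\le1\}$ as part of the torus obtained by identifying the ends of $[-2,3]\times\mathbb R/\mathbb Z$. Extend $K_t$ so that:

- it is a function of $a$ with negative derivative for $-1<a<0$;
- $\partial_aK_t>0$ for $1\le a<2$;
- it is a constant $C_2>v$ outside $\{-1<a<2\}$.

Choose a smooth function $\psi(a)$ with $\psi(0)=0$, with $\psi'<0$ on $(-1,0)$, and with $\psi'>0$ on $(0,2)$. Require also that $\psi(a)=a$ on $[\delta,1]$ and $\psi=1+\varepsilon$ outside $(-1,2)$. For integers $j\ge0$, put
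$$K^j_t=K_t+j\,\psi\circ(\phi_K^t)^{-1}.$$
This generates $\phi_K^t\circ\phi_{j\psi}^t$.

On $\{\delta\le a\le1\}$, the map $\phi^1_{j\psi}$ is the identity and contributes action $j(\psi-a\psi')=0$. So contractible orbits there have actions of fixed points of the modified disk map.

Elsewhere, a point either turns strictly in one direction or is stationary. The stationary points have action $v$ or $C_2+j(1+\varepsilon)$. Consequently,
$$c(K^j)\notin J\quad\text{for all }j\ge0.\tag{8}$$

On the other hand, we have three bounds.

1. $0\le c(K^{j+1})-c(K^j)\le1+\varepsilon$, since $0\le\psi\le1+\varepsilon$.
2. $c(K^0)\le k$. Indeed, $K_t\le k_t+U(a)$ for smooth functions $U$ with $U(1)$ arbitrarily close to $0$.
3. $c(K^j)\ge v$ for large $j$, since then $K^j_t\ge v$ everywhere.

The sequence starts below $\max J$ and eventually exceeds it, with steps shorter than $J$. It must therefore meet $J$, contradicting (8). This proves the claim.

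Applying the claim also to $f^{-1}$ gives
$$\lceil\theta\rceil-1\le u<v\le\lfloor\theta\rfloor+1 .$$
If $\theta\notin\mathbb Z$, this contradicts $v-u>1$. If $\theta\in\mathbb Z$, it forces $\theta\in(u,v)$. This is impossible, since $\theta$ is then the action of a boundary fixed point.

For sharpness, take $(a,\vartheta)\mapsto(a,\vartheta+\rho(a))$, where $\rho=0$ on $[0,1-\varepsilon]$ and $\rho$ increases strictly to $1$ on $[1-\varepsilon,1]$. There are exactly two fixed-point actions, and their difference is $\int_0^1a\rho'(a)\,da\ge1-\varepsilon$. ∎
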